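\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\se}{\mathsf e}
\newcommand{\be}{\mathbf e}
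\newcommand{\bn}{\mathbf n}
\newcommand{\rd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Derivation of the Landau--Lifshitz Equation from Quantum Dynamics\\ of a Bose Gas at Fixed Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive a nonlinear dispersive equation from a many-body Schr\"odinger equation in which neither the density nor the interaction is scaled. The system is a repulsive two-component lattice Bose gas, deep in the Mott phase, in any dimension. The only limit is that of long wavelengths. For arbitrary low energy states the magnetization converges, along subsequences and for all times, to a random weak solution of the Landau--Lifshitz (Schr\"odinger map) equation. If the initial state has no excess energy, all local reduced density matrices follow the smooth solution as long as it exists. The same holds for the nearest neighbour Heisenberg ferromagnet at every fixed spin. The cubic nonlinear Schr\"odinger equation is recovered when one component has a small concentration that is independent of the volume.
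\end{abstract}

\bigskip

AMS Classification Number: 35Q55, 81V70, 82C10, 82D40.

Running title: Derivation of the Landau--Lifshitz equation.

Keywords: Bose--Hubbard model, Schr\"odinger maps, hydrodynamic limit, propagation of chaos.

\section{Introduction}

The low energy motion of a quantum fluid or magnet is usually described by a nonlinear equation for one classical field. Such equations are applied also when the particles are strongly correlated, on the grounds that correlations on the atomic scale only change the coefficients. One would like to deduce both the equation and its coefficients from the linear Schr\"odinger equation of the particles.

This question can be asked in three regimes. In i), the mean field regime, each particle interacts weakly with many others, and the Hartree equation results. In ii), the dilute regime, the forces have short range, only two-body collisions matter, and one finds the cubic nonlinear Schr\"odinger equation. Erd\H os, Schlein and Yau proved this for the potentials $N^{3\beta-1}V(N^\beta x)$ with $0<\beta<1/2$ in \cite{ESY1}, and for $\beta=1$ in \cite{ESY2}. In both regimes a coupling constant or the density tends to zero, and the particles become independent. In iii), the Hamiltonian and the density are fixed and only the wavelength is large. The correlations then survive the limit, and clusters of any number of particles contribute to the coefficients. The present paper treats regime iii) for a class of lattice Bose gases.

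\bigskip

The model is defined as follows. Fix $d\ge1$ and integers $1\le\nu<n_*$, and put $s=\nu/2$. Each site of $\Lambda=(\bZ/L\bZ)^d$ holds at most $n_*$ bosons, which have two internal states $\alpha\in\{\uparrow,\downarrow\}$. The Hilbert space is the tensor product over $\Lambda$ of the spaces $\bigoplus_{j=0}^{n_*}\mathrm{Sym}^j(\bC^2)$, and $a_{x\alpha}$ denotes the annihilation operator restricted to it. The particle number and the spin at $x$ are $N_x=\sum_\alpha a^*_{x\alpha}a_{x\alpha}$ and $S_x=\frac12\sum_{\alpha,\alpha'}a^*_{x\alpha}\sigma_{\alpha\alpha'}a_{x\alpha'}$, where $\sigma$ is the vector of Pauli matrices. The Hamiltonian is
\begin{equation}\label{eq:H}
H=H_0+t\,\cT,\qquad H_0=\sum_x(N_x-\nu)^2,\qquad
\cT=-\sum_{\{x,y\}}\sum_\alpha\big(a^*_{x\alpha}a_{y\alpha}+a^*_{y\alpha}a_{x\alpha}\big),
\end{equation}
where $\{x,y\}$ runs over nearest neighbour bonds. At fixed particle number this is, up to a constant, the Bose--Hubbard Hamiltonian with a repulsion that does not depend on the internal state. We assume $0<t\le t_0(d,\nu,n_*)$, with $t_0$ from Proposition \ref{prop:nf}. \emph{The number $t$ stays fixed as $L\to\infty$.}

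We will see that the ground states of $H$ have $\nu L^d$ particles and form one multiplet of total spin $sL^d$. Let $E_0$ be their energy, and let $\Psi_n$ be the ground state polarized along $n\in S^2$. Let $\omega_L(k)$ be the lowest eigenvalue of $H-E_0$ on states of quasi-momentum $k$ with $\nu L^d$ particles, exactly one of them $\downarrow$. Two constants enter the limit:
\begin{equation}\label{eq:D}
D_L=\Big(\frac L{2\pi}\Big)^2\omega_L\Big(\frac{2\pi}Le_1\Big),\qquad p_L=\la\Psi_n,N_0(N_0-1)\Psi_n\ra .
\end{equation}
The first measures the exact inverse effective mass of a flipped spin, and the second the exact on-site pair correlation. Both are bounded above and below, uniformly in $L$.

We also allow a weak dependence of the repulsion on the internal state. For $\kappa\in\bR$ let
\begin{equation}\label{eq:Hk}
H_\kappa=H+\frac{\kappa\nu D_L}{p_LL^2}\sum_x\Big((S_x^3)^2-\frac\nu4\Big),\qquad
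\sH=\frac{L^{2-d}}{sD_L}\,(H_\kappa-E_0).
\end{equation}
The basic case is $\kappa=0$. Given unit vectors $\psi_L$, we follow the Schr\"odinger evolution on the time scale $L^2$,
\[
\psi_{L,\tau}=\exp\big(-i\tau L^2H_\kappa/D_L\big)\psi_L .
\]
We say that $\psi_L$ has \emph{low energy} if $\sup_L\la\psi_L,\sH\psi_L\ra<\infty$. This is the order of the energy needed to turn the spins through angles of order one across the system. For $\ph\in C^\infty(\bT^d;\bR^3)$, with $\bT^d=(\bR/\bZ)^d$, the macroscopic magnetization is
\[
M(\ph)=\frac1{sL^d}\sum_x\ph(x/L)\cdot S_x .
\]

The limiting equation is the Landau--Lifshitz equation \cite{LL} for a map $n(\tau):\bT^d\to S^2$,
\begin{equation}\label{eq:LL}
\partial_\tau n=n\times(\Delta n-\kappa n_3\be),\qquad \be=(0,0,1),
\end{equation}
with the energy $\cE(n)=\frac12\int(|\nabla n|^2+\kappa n_3^2)$. By a \emph{weak solution} we mean a curve of sphere-valued maps, weakly continuous in $L^2$ and bounded in $H^1$, such that for all smooth $\ph$
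\begin{equation}\label{eq:weak}
\frac{\rd}{\rd\tau}\la\ph,n\ra=\cV_\ph(n):=-\int\partial_a\ph\cdot(n\times\partial_an)-\kappa\int n_3\,\ph\cdot(n\times\be).
\end{equation}
Repeated indices $a,b$ are summed over $1,\dots,d$. We write $A_x$ for the translate of an operator $A$ by $x$. Our main result states that the gas is everywhere locally in an interacting ground state, whose polarization moves according to \eqref{eq:LL}.

\begin{theorem}\label{thm:main}
Let $m$ be a smooth solution of \eqref{eq:LL} on $[-T,T]$ with $m(0)=m_0$. Suppose that $\psi_L$ has low energy and that $\la\psi_L,M(\ph)\psi_L\ra\to\la\ph,m_0\ra$ for all smooth $\ph$. Assume either
\begin{itemize}
\item[(a)] $\limsup_L\la\psi_L,\sH\psi_L\ra\le\cE(m_0)$, or
\item[(b)] $d=1$ and $\kappa=0$.
\end{itemize}
Then, for every operator $A$ acting on a fixed finite set of sites,
\begin{equation}\label{eq:main}
\lim_{L\to\infty}\ \sup_{|\tau|\le T}\ \frac1{L^d}\sum_x\Big|\la\psi_{L,\tau},A_x\psi_{L,\tau}\ra-\la\Psi_{m(\tau,x/L)},A\,\Psi_{m(\tau,x/L)}\ra\Big|=0 .
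\end{equation}
\end{theorem}

Every smooth profile $m_0$ is realized by states satisfying (a). One may take the ground state in a suitable weak external field, which is switched off at $\tau=0$; see Proposition \ref{prop:prep}. Smooth solutions exist for short times in all dimensions, and for all times in case (b) (see \cite{SSB,JS}). In case (b), equation \eqref{eq:LL} is mapped to the focusing cubic Schr\"odinger equation by the Hasimoto transformation \cite{La}.

The second theorem needs no preparation of the data, and it continues past the formation of singularities.

\begin{theorem}\label{thm:weak}
Let $\psi_L$ have low energy, and let $T>0$. Every subsequence has a further subsequence for which the following holds. There is a probability measure $\bP$ on pairs $(n,\se)$, where $n$ is a weak solution of \eqref{eq:LL} on $[-T,T]$ and $\se\in\bR$, such that for all $k$ and all smooth $\ph_1,\dots,\ph_k$
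\begin{equation}\label{eq:conv}
\big\la\psi_{L,\tau},M(\ph_1)\cdots M(\ph_k)\psi_{L,\tau}\big\ra\longrightarrow\int\prod_{j=1}^k\la\ph_j,n(\tau)\ra\,\rd\bP
\end{equation}
uniformly in $|\tau|\le T$. Moreover, $\sup_{|\tau|\le T}\cE(n(\tau))\le\se$ almost surely, and $\int\se\,\rd\bP\le\liminf\la\psi_L,\sH\psi_L\ra$ along the subsequence.
\end{theorem}

The equation of \cite{ESY1} reappears, in every dimension, when the $\downarrow$ particles are a small fraction of the gas. Here the volume tends to infinity first, at a fixed concentration of order $\eps^2$.

\begin{corollary}\label{cor:nls}
Let $b_0\ge0$, and let $u$ be a smooth solution of
\[
i\partial_\tau u=-\Delta u+b_0|u|^2u\qquad\text{on }[-T,T]\times\bT^d .
\]
For small $\eps>0$ take $\kappa=2b_0/\eps^2$, and define $m_0$ by $m_{0,1}+im_{0,2}=\eps u(0)$ and $m_{0,3}>0$. Suppose that $\psi_L$ has the magnetization profile $m_0$ and satisfies (a). Then for $|\tau|\le T$ and $\ph\in C^\infty(\bT^d;\bR)$
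\[
\limsup_{L\to\infty}\Big\|\Big(\frac{e^{-i\kappa\tau}}{\eps sL^d}\sum_x\ph(x/L)\,a^*_{x\uparrow}a_{x\downarrow}-\int\ph\,u(\tau)\Big)\psi_{L,\tau}\Big\|\le C\eps^2\|\ph\|_{L^2},
\]
with $C$ depending only on $u$, $b_0$, $T$ and $d$.
\end{corollary}

The proofs also cover the standard quantum ferromagnet.

\begin{theorem}\label{thm:heis}
Fix any spin $s\in\frac12\mathbb N$. Theorems \ref{thm:main} and \ref{thm:weak} hold for
\begin{equation}\label{eq:heis}
H=\sum_{\{x,y\}}(s^2-S_x\cdot S_y),\qquad H_\kappa=H+\frac{\kappa D_L}{2sL^2}\sum_xS^3_xS^3_{x+e_1},
\end{equation}
where now $D_L\to s$.
\end{theorem}

For $s=1/2$, \eqref{eq:heis} is a one-component gas of hard core bosons with nearest neighbour attraction \cite{MM}. Its local density $(1-m_3)/2$ may take any value in $[0,1]$.

\bigskip

We now compare with earlier work. Regime i) goes back to Hepp \cite{He} and Spohn \cite{Sp}; see \cite{PPS} for large volumes at high density. In regime ii), the results of \cite{ESY1,ESY2} were made quantitative in \cite{P,BOS,BS}. They were extended to three-body forces in \cite{TV}, and combined with a semiclassical limit in \cite{CSZ}. The Landau--Lifshitz equation was derived by Moser, Prets and Spitzer \cite{MPS} and by Fr\"ohlich, Knowles and Lenzmann \cite{FKL}, in limits where the range of the interaction or the spin tends to infinity. These belong to regime i). In regime iii), Nachtergaele and Yau \cite{NY} obtained the Euler equations for fermions, assuming among other things an unproved ergodic property of the dynamics. To our knowledge no nonlinear dispersive equation has previously been derived in regime iii), even for the model \eqref{eq:heis}.

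The polarization of the ground states of such Bose gases was proved by Eisenberg and Lieb \cite{EL}. The reduction of \eqref{eq:H} to \eqref{eq:heis} at order $t^2$ is well known \cite{KS,DDL}. It does not give Theorem \ref{thm:main}, since all higher orders in $t$ contribute on the time scale $L^2$.

\bigskip

The proof has the three parts of \cite{ESY1}: an a-priori estimate, convergence to an infinite hierarchy, and uniqueness. The main difficulty is the second part, because no small parameter is available to close the hierarchy. We use three observations. First, one quasi-local unitary transformation straightens both the ground states and the whole band of single spin flips. The current then equals a Heisenberg current, up to terms bounded by the energy density. Second, an identity for three spins replaces one factor in this current by a macroscopic average, with an error that is a \emph{product} of two gradients. Third, the exact energy inequality follows from the positivity of the Hamiltonian under local spin rotations.

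Several tools are borrowed. The unitary combines the Schrieffer--Wolff transformation (see \cite{DFF}) with the quasi-adiabatic flow of Hastings and Wen \cite{HW,BMNS}, and its gap is controlled by the continuity argument of Bravyi and Hastings \cite{BH}. Moving a spin along a path is a standard device in hydrodynamic limits \cite{GPV}; for the ferromagnet see \cite{CGS}. The description of a hierarchy by a measure on classical fields follows \cite{AN,CHPS}. The stability estimate in Section \ref{sec:unique} is a relative energy argument, of the kind used by Dumas and Sueur \cite{DS}. A cubic Schr\"odinger regime of the classical equation \eqref{eq:LL} was studied in \cite{dLG}.

We do not obtain a rate of convergence in $L$. The superfluid phase of \eqref{eq:H}, unbounded occupation numbers, and gases in the continuum remain open.

\section{The Hierarchy}
\setcounter{equation}{0}

The correlation functions on the left of \eqref{eq:conv} take the place of the $k$-particle marginals. Let $G_{xy}=s^2-S_x\cdot S_y$. For $x\ne y$ and $\theta,\theta'\in\bR^3$,
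\begin{equation}\label{eq:comm}
i[\theta\cdot S_x+\theta'\cdot S_y,\,G_{xy}]=(\theta'-\theta)\cdot(S_x\times S_y).
\end{equation}
Thus, for the model \eqref{eq:heis} with $\kappa=0$, the time derivative of $M(\ph)$ is
\begin{equation}\label{eq:formal}
-\frac{L^{2-d}}{sD_L}\sum_{x,a}\Big[\ph\Big(\frac{x+e_a}L\Big)-\ph\Big(\frac xL\Big)\Big]\cdot(S_x\times S_{x+e_a}).
\end{equation}
If we formally substitute $s\,n(x/L)$ for $S_x$, where $n$ is a random field with law $\mu_\tau$, we obtain the \emph{Landau--Lifshitz hierarchy}
\begin{equation}\label{eq:hier}
\frac{\rd}{\rd\tau}\int\prod_{j=1}^k\la\ph_j,n\ra\,\rd\mu_\tau=\sum_{j=1}^k\int\cV_{\ph_j}(n)\prod_{l\ne j}\la\ph_l,n\ra\,\rd\mu_\tau,\qquad k\ge1 .
\end{equation}
A point mass solves \eqref{eq:hier} exactly when it follows \eqref{eq:weak}. The substitution has to be justified, since the operator \eqref{eq:formal} has norm of order $L$ and each spin has fluctuations of order one. For the Bose gas there is a further difficulty: the current is a hopping operator, and the coefficient $D_L$ does not appear in it.

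\section{Spaces of Local Observables}\label{sec:local}

We identify $\Lambda$ with the integer points of $(-L/2,L/2]^d$, use the maximum norm, and set $\Lambda_r=\{y:|y|\le r\}$. Throughout, $L$ is large and constants are independent of $L$. Let $\pi_r$ be the normalized partial trace over the sites outside $\Lambda_r$. A family of operators, indexed by $L$ and possibly by other parameters, is \emph{almost local} if
\[
\|A\|+\sup_r(1+r)^k\|A-\pi_rA\|\le C_k\qquad\text{for every }k,
\]
uniformly in the family. It is \emph{exponentially local} if $\|A\|+\sup_re^r\|A-\pi_rA\|\le C$. We write $\Sigma(A)=\sum_xA_x$.

If $A$ is almost local and $\Theta=\sum_y\theta_y\cdot S_y$ with $|\theta_y|\le C(1+|y|)^p$, then $[\Theta,A]$ is almost local. To see this, expand $A$ in the differences $\pi_rA-\pi_{r-1}A$. An operator is called \emph{invariant} if it commutes with the total particle number and with the total spin $S_\Lambda$. It is called \emph{real} if it has a real matrix in the occupation number basis.

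We need the Lieb--Robinson bound in the following form (see \cite{NSY}, Sections 3 and 4). Let $\alpha_\sigma$ be the Heisenberg evolution generated by $\Sigma(g_\sigma)$, where $g_\sigma$ is self-adjoint, almost local and continuous in $\sigma$. If $A$ is supported in $\Lambda_{r_0}$ and $r\ge r_0$, then for every $k$
\[
\|\alpha_\sigma(A)-\pi_r\alpha_\sigma(A)\|\le C_k\|A\|(1+r_0)^d\,e^{C_k|\sigma|}(1+r-r_0)^{-k}.
\]
If $g_\sigma$ is exponentially local, the last two factors may be replaced by $e^{C|\sigma|-c(r-r_0)}$. Splitting $A$ at the radius $r/2$, and time integrals at $|\sigma|=c'r$, gives the following standard consequence.

\begin{lemma}\label{lm:LR}
Let $A$ be almost local. Then $\alpha_\sigma(A)$ is almost local for $|\sigma|\le1$. If $g_\sigma$ is exponentially local, and $f$ is bounded and decays faster than every power, then $\int f(\sigma)\alpha_\sigma(A)\,\rd\sigma$ is almost local. The resulting bounds depend only on the bounds for $A$, $g$ and $f$.
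\end{lemma}

For $n\in S^2$ let $|n\ra$ be the one-site state with $\nu$ particles, all polarized along $n$. Put $\Omega_n=|n\ra^{\otimes\Lambda}$ and $\Omega=\Omega_\be$. The \emph{symbol} of $A$ is the function $n\mapsto\la\Omega_n,A\Omega_n\ra$. We call $A$ \emph{null} if $A\Omega_n=A^*\Omega_n=0$ for all $n$.

For $X\subset\Lambda$ let $P_X$ be the projection, acting on the sites of $X$, onto the span of the vectors $|n\ra^{\otimes X}$. This span is the irreducible representation of spin $s|X|$. In particular, $\Pi_x=P_{\{x\}}$ is the projection onto $N_x=\nu$. We set
\[
\Pi_X=\prod_{x\in X}\Pi_x,\qquad Q_{xy}=1-P_{\{x,y\}},\qquad \cK=\sum_\ell Q_\ell,
\]
where $\ell$ runs over nearest neighbour bonds. The unitary that exchanges the sites $x$ and $y$ is denoted by $Z_{xy}$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lm:Q}
\begin{itemize}
\item[(a)] $\|(1-Z_{xy})\chi\|\le2\|Q_{xy}\chi\|$, and $\sum_x\|Q_{x,x+w}\chi\|^2\le C|w|^2\la\chi,\cK\chi\ra$ for $w\ne0$.
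\item[(b)] $1-P_X\le C\sum_{x\ne y\in X}Q_{xy}$ if $|X|\ge2$.
\item[(c)] For every almost local family of null operators $A$ there are weights $c_\ell\ge0$, decaying faster than every power of the distance from $\ell$ to $0$, such that
\[
|\la\chi,A\chi'\ra|\le\Big(\sum_\ell c_\ell\|Q_\ell\chi\|^2\Big)^{1/2}\Big(\sum_\ell c_\ell\|Q_\ell\chi'\|^2\Big)^{1/2}.
\]
\end{itemize}
\end{lemma}

Finally, let $\cM$ be the space of single spin flips. It has the orthonormal basis $|y\ra=(2s)^{-1/2}(S^1_y-iS_y^2)\Omega$, $y\in\Lambda$. The operator $G_{yz}$, $y\neq z$, annihilates $\Omega$ and acts on $\cM$ as $s(|y\ra-|z\ra)(\la y|-\la z|)$.

\section{Outline of the Proof of the Main Theorems}\label{sec:outline}

{\it Step 1: Normal form.} Proposition \ref{prop:nf} gives a unitary $\cW$ with $\cW^*H\cW=E_0+\Sigma(h)$, where $h\ge0$ is almost local and null, and $\Psi_n=\cW\Omega_n$. Conjugation by $\cW$ changes $M(\ph)$ by $O(1/L)$ in norm. We may therefore work with $\psi_\tau=\cW^*\psi_{L,\tau}$.

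\medskip

{\it Step 2: A-priori estimates.} Energy conservation gives $\la\psi_\tau,\cK\psi_\tau\ra\le CL^{d-2}$ for all $\tau$. In Section \ref{sec:apriori} we use this bound to control the current.

\medskip

{\it Step 3: Compactness.} By Theorem \ref{thm:compact}, a subsequence of the correlation functions converges to the moments of measures $\mu_\tau$ on sphere-valued maps in $H^1$.

\medskip

{\it Step 4: Convergence.} In Section \ref{sec:conv} we show that $\mu_\tau$ solves \eqref{eq:hier} and satisfies an energy inequality. This yields Theorem \ref{thm:weak}.

\medskip

{\it Step 5: Uniqueness.} Assume the hypotheses of Theorem \ref{thm:main}, and let $\bP$ be any limit given by Theorem \ref{thm:weak}. The mean of $n(0)$ is $m_0$, and $|n(0)|=|m_0|=1$. Hence $n(0)=m_0$ almost surely. In case (a) we have $\se\ge\cE(m_0)\ge\int\se\,\rd\bP$, so $\se=\cE(m_0)$ almost surely, and Theorem \ref{thm:unique} gives $n=m$. In case (b) the same conclusion follows from Proposition \ref{prop:1d}. Thus the whole sequence converges. Since $\{m(\tau)\}$ is compact in the supremum norm, we obtain
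\begin{equation}\label{eq:align}
\la\psi_\tau,M(m(\tau))\psi_\tau\ra\to1\qquad\text{uniformly in }|\tau|\le T .
\end{equation}

{\it Step 6: Local observables and conclusion.} Write $m_x=m(\tau,x/L)$. On the site $x$,
\[
1-|m_x\ra\la m_x|\le s-m_x\cdot S_x+C(1-\Pi_x).
\]
By \eqref{eq:align} and Step 2, the expectation of the right side tends to zero on average over $x$. So for fixed $r$ the reduced state of $\psi_\tau$ on $x+\Lambda_r$ approaches $\bigotimes_y|m_y\ra\la m_y|$ in trace norm, on average over $x$. This product differs from the restriction of $\Omega_{m_x}$ by $O(1/L)$. Since $\cW^*A\cW$ is almost local, we can replace it by $\pi_r(\cW^*A\cW)$ and let $r\to\infty$ after $L\to\infty$. This proves \eqref{eq:main}.

\section{Normal Form of the Hamiltonian}\label{sec:nf}

\begin{proposition}\label{prop:nf}
There is $t_0>0$ with the following property. For $0<t\le t_0$ there are an invariant unitary $\cW$, commuting with translations, and a self-adjoint almost local operator $h$, such that $\cW^*H\cW=E_0+\Sigma(h)$ and:
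\begin{itemize}
\item[(i)] $h$ is invariant and null, and $h\ge t^2\sum_aQ_{0,e_a}$.
\item[(ii)] $h\cM\subset\cM$. The matrix $h(y,z)=\la y|h|z\ra$ is real and symmetric, has zero row sums, and decays faster than every power of $|y|+|z|$. Moreover,
\begin{equation}\label{eq:Dab}
D_{ab}:=\sum_{y,z}h(y,z)y_az_b=-\frac12\sum_{y,z}h(y,z)(z-y)_a(z-y)_b=D_L\delta_{ab}+O(L^{-2}).
\end{equation}
\item[(iii)] If $A$ is almost local, so is $\cW^*A\cW$. Also $\|\cW^*M(\ph)\cW-M(\ph)\|\le C_\ph/L$.
\end{itemize}
In addition, $D_L=\nu t^2(1+O(t)+O(L^{-2}))$ and $p_L\ge ct^2$.
\end{proposition}

By (i) and Lemma \ref{lm:Q}, the ground space of $H$ is the range of $\cW P_\Lambda$, and we may take $\Psi_n=\cW\Omega_n$.

\begin{proof}
In this proof all constants and all locality bounds are independent of $t\le t_0$.

\medskip
{\it 1. Two orders of perturbation theory.} The spectrum of $H_0$ consists of integers. Hence any operator decomposes as $A=\sum_{j\in\bZ}A^{[j]}$ with $[H_0,A^{[j]}]=jA^{[j]}$, and each $A^{[j]}$ is supported where $A$ is. Put $\bar A=A^{[0]}$ and $\hat A=\sum_{j\ne0}A^{[j]}/j$, so that $[\hat A,H_0]=\bar A-A$. Define
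\[
\cT'=\tfrac12[\hat\cT,\cT+\bar\cT],\qquad Y=t\hat\cT+t^2\widehat{\cT'} .
\]
The operator $Y$ is real and anti-self-adjoint, and it is a sum of invariant terms of bounded range. Expansion in commutators gives
\[
e^YHe^{-Y}=H_0+t\bar\cT+t^2\overline{\cT'}+t^3\Sigma(h_3).
\]
The $j$-fold commutator of $Y$ with the density of $H$ consists of at most $C^jj!$ terms. Each has norm at most $(Ct)^j$ and is supported in $\Lambda_{Cj}$. So for small $t_0$ the series converges, and $h_3$ is exponentially local, real, self-adjoint and invariant.

Let $\cT_\ell$ be the term of $\cT$ on the bond $\ell$, and let $X=\Lambda_2$. A hop between two sites with $\nu$ particles raises $H_0$ by $2$, and only a hop on the same bond can undo it. For $\ell=\{0,e_a\}$ and $\ell'$ meeting $\ell$, it follows that $\bar\cT_\ell\Pi_X=0$ and
\[
\tfrac12\Pi_X[\hat\cT_\ell,\cT_{\ell'}+\bar\cT_{\ell'}]\Pi_X=-\tfrac12\delta_{\ell\ell'}\Pi_X\cT_\ell^2\Pi_X=\delta_{\ell\ell'}\big(2G_\ell-\nu(\nu+1)\big)\Pi_X .
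\]
Here we used that $\sum_{\alpha,\alpha'}a^*_{y\alpha}a_{x\alpha}a^*_{x\alpha'}a_{y\alpha'}=\nu+\nu^2/2+2S_x\cdot S_y$ when $N_x=N_y=\nu$. Therefore
\[
e^YHe^{-Y}=\text{const}+\Sigma(h_2)+t^3\Sigma(h_3),\qquad h_2=(N_0-\nu)^2+2t^2\sum_aG_{0,e_a}\Pi_X+t\,h_1 ,
\]
where $h_1=(1-\Pi_X)h_1(1-\Pi_X)$ is bounded and supported in $X$. The operator $h_2$ is real, invariant and null, and it commutes with $H_0$. Since $G_\ell\Pi_X\ge Q_\ell\Pi_X\ge Q_\ell-(1-\Pi_X)$,
\begin{equation}\label{eq:h2}
h_2\ge(1-\Pi_0)-Ct\sum_{y\in X}(1-\Pi_y)+2t^2\sum_aQ_{0,e_a},\qquad \pm\big(\Sigma(h_2)-H_0\big)\le Ct(H_0+\cK).
\end{equation}

{\it 2. The flow.} For $\zeta\in[0,1]$ let $H^\zeta=\Sigma(h_2+\zeta t^3h_3)$, and let $\alpha_\sigma^\zeta$ be its Heisenberg evolution. Choose a real even Schwartz function $f$ with $\int f=1$, whose Fourier transform is supported in $[-\frac14,\frac14]$. Let $f_1$ be the odd function with $f_1(\sigma)=\int_\sigma^\infty f$ for $\sigma>0$. Set
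\[
\cF^\zeta(A)=\int f(\sigma)\alpha^\zeta_\sigma(A)\,\rd\sigma,\qquad \cI^\zeta(A)=\int f_1(\sigma)\alpha^\zeta_\sigma(A)\,\rd\sigma .
\]
Integration by parts gives $\cF^\zeta(A)=A+i[H^\zeta,\cI^\zeta(A)]$. The matrix elements of $\cF^\zeta(A)$ vanish between eigenvectors of $H^\zeta$ whose energies differ by more than $1/4$.

Let $W_\zeta$ solve $\partial_\zeta W_\zeta=it^3\Sigma(\cI^\zeta(h_3))W_\zeta$ with $W_0=1$. It is real and invariant, and it commutes with translations. Differentiation shows that
\begin{equation}\label{eq:flow}
\tilde H^\zeta:=W_\zeta^*H^\zeta W_\zeta=\Sigma(h_2)+t^3\int_0^\zeta\Sigma(\tilde h_{\zeta'})\,\rd\zeta',\qquad \tilde h_\zeta=W_\zeta^*\cF^\zeta(h_3)W_\zeta .
\end{equation}
The operators $\tilde h_\zeta$ are real and invariant. By Lemma \ref{lm:LR} they are almost local.

\medskip
{\it 3. The gap in two sectors.} For $j=0,1$ let $\cS_j$ be the space of states with $\nu L^d$ particles, exactly $j$ of them $\downarrow$. Invariant operators preserve $\cS_j$, and we have $\Pi_\Lambda\cS_0=\bC\Omega$ and $\Pi_\Lambda\cS_1=\cM$. Say that $\zeta$ is \emph{good} if, for $j=0,1$, the lowest $\dim(\Pi_\Lambda\cS_j)$ eigenvalues of $\tilde H^\zeta$ in $\cS_j$ lie more than $1/4$ below the others.

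The operator $Q_{xy}$ is at most $(1-\Pi_x)+(1-\Pi_y)$ plus the number of $\downarrow$ particles at $x$ and $y$. Hence
\begin{equation}\label{eq:Ksector}
\cK\le C(H_0+1)\qquad\text{on }\cS_0\oplus\cS_1 .
\end{equation}
Since $\tilde H^0=\Sigma(h_2)$ commutes with $\Pi_\Lambda$, \eqref{eq:h2} and \eqref{eq:Ksector} show that $0$ is good, and that the low spectral projection at $\zeta=0$ is $\Pi_\Lambda$.

Suppose that all points of $[0,\zeta_0)$ are good. On this interval every translate of $\tilde h_\zeta$ commutes with the low spectral projection of $\tilde H^\zeta$ in $\cS_j$. So does $\partial_\zeta\tilde H^\zeta$, and therefore this projection does not depend on $\zeta$. It follows that $\tilde h_\zeta$ and $\tilde H^\zeta$ commute with $\Pi_\Lambda$ on $\cS_0\oplus\cS_1$ for all $\zeta\le\zeta_0$.

In particular $\Omega$ is an eigenvector of $\tilde h_\zeta$, say with eigenvalue $\lambda_\zeta$. By invariance, $\tilde h_\zeta-\lambda_\zeta$ is null. Lemma \ref{lm:Q}(c), together with \eqref{eq:h2}--\eqref{eq:Ksector}, now gives a constant $E'$ such that
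\[
\pm\big(\tilde H^{\zeta_0}-E'-H_0\big)\le Ct(H_0+1)\qquad\text{on }\cS_0\oplus\cS_1 .
\]
Thus, on these sectors, $\tilde H^{\zeta_0}-E'$ is at most $Ct$ on the range of $\Pi_\Lambda$ and at least $1-2Ct$ on its orthogonal complement. For small $t_0$ the gap exceeds $1/2$. By continuity, every $\zeta\in[0,1]$ is good.

\medskip
{\it 4. A positive density.} Set $\cW=e^{-Y}W_1$ and $h'=h_2+t^3\int_0^1(\tilde h_\zeta-\lambda_\zeta)\,\rd\zeta$. Then $\cW^*H\cW=\text{const}+\Sigma(h')$. The operator $h'$ is real, invariant and null, and it preserves $\cM$. By Lemma \ref{lm:Q}(c), $h'\ge h_2-t^3\sum_\ell c_\ell Q_\ell$. Let $\ell_0$ be the bond $\{0,e_a\}$ parallel to $\ell$. With $C$ from the first inequality in \eqref{eq:h2}, define
\[
h=h'+Ct\sum_{y\in X}(\Pi_0-\Pi_y)+t^3\sum_\ell c_\ell(Q_\ell-Q_{\ell_0}).
\]
Then $\Sigma(h)=\Sigma(h')$, and $h$ retains the properties just listed. By \eqref{eq:h2}, $h\ge t^2\sum_aQ_{0,e_a}$ for small $t_0$. This proves (i), and the constant is $E_0$.

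\medskip
{\it 5. The remaining claims.} The row sums of $h(y,z)$ vanish because $\sum_y|y\ra$ lies in the range of $P_\Lambda$. The decay follows from almost locality and $h\Omega=0$. The space $\cM$ contains one vector of each quasi-momentum, and by part 3 it carries the low spectrum in $\cS_1$. Hence
\[
\omega_L(k)=\sum_{y,z}h(y,z)\cos k\cdot(z-y)=D_{ab}k_ak_b+O(|k|^4).
\]
The function $\omega_L$ has the lattice symmetries of $H$. Evaluating it at $2\pi e_a/L$ and $2\pi(e_a\pm e_b)/L$ gives \eqref{eq:Dab}. The contribution of $h_2$ to $D_{ab}$ is $\nu t^2\delta_{ab}$, and that of $h'-h_2$ is $O(t^3)$. This gives the expansion of $D_L$.

Both factors of $\cW$ are generated by operators $\Sigma(g)$ with $g$ almost local and invariant. The first claim in (iii) therefore follows from Lemma \ref{lm:LR}. The second follows from
\[
\Big[g_x,\sum_y\ph(y/L)\cdot S_y\Big]=\Big[g_x,\sum_y\big(\ph(y/L)-\ph(x/L)\big)\cdot S_y\Big]=O(1/L).
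\]
Finally, $p_L=\nu(\nu-1)+\|(N_0-\nu)\cW\Omega\|^2$, and $\cW^*(N_0-\nu)\cW\Omega=-\frac t2(N_0-\nu)\cT\Omega+O(t^2)$. Hence $p_L\ge ct^2$.
\end{proof}

From now on $t$ is fixed. We keep the symbol $\sH$ for $\cW^*\sH\cW$, so that
\begin{equation}\label{eq:dressed}
\sH=\sH_0+\sV,\qquad \sH_0=\frac{L^{2-d}}{sD_L}\Sigma(h),\qquad \sV=L^{-d}\Sigma(v),
\end{equation}
with $v$ self-adjoint and almost local. In $\Psi_n$ all particles have the same internal state, so the expectation of $(S_0^3)^2$ is $(\nu+p_Ln_3^2)/4$. By \eqref{eq:Hk}, \emph{the symbol of $v$ is $\kappa n_3^2/2$.}

The proofs of Theorems \ref{thm:main} and \ref{thm:weak} use only (i)--(iii), the bounds on $D_L$, and this description of $v$. For the model \eqref{eq:heis} all of these hold with $\cW=1$, $h=\sum_aG_{0,e_a}$, $\Pi_x=1$, $n_*=\nu=2s$, and $1$ in place of $t$. Theorem \ref{thm:heis} is therefore proved at the same time.

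\section{A-Priori Estimates}\label{sec:apriori}

Up to a phase, $\psi_\tau=\exp(-i\tau sL^d\sH)\psi_0$. Choose $C_0$ such that $\sH+C_0\ge1+\sH_0$ for all $L$, and set
\[
R=(\sH+C_0)^{-1},\qquad \tn\chi^2=\|\chi\|^2+L^{2-d}\la\chi,\cK\chi\ra .
\]
Then $0<R\le1$. For a low energy sequence we have
\begin{equation}\label{eq:apriori}
\sup_\tau\tn{\psi_\tau}\le C,\qquad \tn{R\chi}\le C\|\chi\|,\qquad \tn{M(\ph)\chi}\le C_\ph\tn\chi .
\end{equation}
The first two bounds follow from Proposition \ref{prop:nf}(i) and the conservation of $\sH$. The third follows from $\|[Q_\ell,M(\ph)]\|\le C_\ph L^{-d-1}$, which holds because $Q_\ell$ is invariant.

Let $B_1,\dots,B_d\in C^\infty(\bT^d;\bR^3)$. A \emph{twist with gradient $B$} is a family of operators
\[
\Theta^x=\sum_y\theta^x_y\cdot S_{x+y},\qquad \big|\theta^x_y-L^{-1}y_aB_a(x/L)\big|\le C|y|^2L^{-2}.
\]
We define its current, and the elementary currents for $w\in\bZ^d$ with $w\ne0$ in $\Lambda$, by
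\[
J(\Theta)=\frac{L^{2-d}}{sD_L}\sum_xi[\Theta^x,h_x],\qquad I_w(B_a)=\frac{L^{1-d}}{s^2}\sum_xB_a(x/L)\cdot(S_x\times S_{x+w}).
\]

\begin{lemma}\label{lm:current}
We have $|\la\chi,I_w(B_a)\chi'\ra|\le C|w|\,\|B_a\|_\infty\tn\chi\,\tn{\chi'}$, and
\begin{equation}\label{eq:JI}
\la\chi,J(\Theta)\chi'\ra=-\frac1{2D_L}\sum_{y\ne z}h(y,z)(z-y)_a\la\chi,I_{z-y}(B_a)\chi'\ra+O\big(L^{-1}\tn\chi\,\tn{\chi'}\big).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $A$ is odd under an exchange $Z$, that is, $ZAZ=-A$. Then
\begin{equation}\label{eq:odd}
2A=(1-Z)A+A(1-Z).
\end{equation}
This applies to $S_x\times S_{x+w}$ with $Z=Z_{x,x+w}$. The first bound follows from Lemma \ref{lm:Q}(a) and the Schwarz inequality in $x$.

Next let $g=-(2s)^{-1}\sum_{y\ne z}h(y,z)G_{yz}$. By Proposition \ref{prop:nf}(ii), $g$ and $h$ agree on $\bC\Omega+\cM$. So $h''=h-g$ is almost local and invariant, and it annihilates $\bC\Omega+\cM$. An operator that is linear in the spins maps $\Omega$ into $\bC\Omega+\cM$. Hence $[\Theta^x,h''_x]$ annihilates $\Omega$. After a global rotation, the same argument shows that it annihilates every $\Omega_n$.

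Thus the operators $iL[\Theta^x,h''_x]$, translated back to the origin, form an almost local family of null operators. By Lemma \ref{lm:Q}(c), the contribution of $h''$ to $\la\chi,J(\Theta)\chi'\ra$ is $O(L^{-1}\tn\chi\,\tn{\chi'})$.

For the contribution of $g$ we use \eqref{eq:comm} and
\[
\theta_z^x-\theta^x_y=L^{-1}(z-y)_aB_a\big((x+y)/L\big)+O\big((|y|+|z|)^2L^{-2}\big).
\]
The main term gives the sum in \eqref{eq:JI}. The error term is controlled by the first bound, whose proof did not use the smoothness of $B_a$, and by the decay of $h(y,z)$.
\end{proof}

For smooth $\ph$, the choice $\theta^x_y=\ph((x+y)/L)-\ph(x/L)$ defines a twist $\Theta_\ph$ with gradient $B_a=\partial_a\ph$. Since $h$ is invariant and $v$ is almost local,
\begin{equation}\label{eq:eom}
sL^d\,i[\sH,M(\ph)]=-J(\Theta_\ph)+L^{-d}\sum_x\ph(x/L)\cdot i[v_x,S_\Lambda]+O(1/L),
\end{equation}
where the error is in operator norm. Together with Lemma \ref{lm:current} and \eqref{eq:apriori}, this implies
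\begin{equation}\label{eq:commbounds}
|\la\chi,[\sH,M(\ph)]\chi'\ra|\le C_\ph L^{-d}\tn\chi\,\tn{\chi'},\qquad \|[R,M(\ph)]\|\le C_\ph L^{-d}.
\end{equation}
For the second bound we used $[R,M]=-R[\sH,M]R$. We also have $\|[M(\ph),M(\ph')]\|\le CL^{-d}$.

\section{Compactness}\label{sec:compact}

Let $\cX$ be the set of pairs $(n,\rho)$ with $n\in L^\infty(\bT^d;\bR^3)$, $|n|\le n_*/\nu$ and $\rho\in[0,1]$. With the weak* topology on $n$, it is compact and metrizable. A \emph{polynomial} $F$ is a fixed linear combination of products of $R$ and operators $M(\ph)$. It also defines a continuous function on $\cX$, by substituting $\rho$ for $R$ and $\la\ph,n\ra$ for $M(\ph)$.

\begin{theorem}\label{thm:compact}
Every low energy sequence has a subsequence, and a weakly continuous family of probability measures $\mu_\tau$ on $\cX$, such that
\begin{equation}\label{eq:limit}
\la\psi_\tau,F\psi_\tau\ra\to\int F\,\rd\mu_\tau
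\end{equation}
for every polynomial $F$, locally uniformly in $\tau$. Moreover, $|n|=1$ holds $\mu_\tau$-almost surely, and $\sup_\tau\int\|\nabla n\|_{L^2}^2\,\rd\mu_\tau<\infty$.
\end{theorem}

\begin{proof}[Proof of \eqref{eq:limit}]
For a product $F=F_1\cdots F_k$ of the generators,
\begin{equation}\label{eq:deriv}
\frac{\rd}{\rd\tau}\la\psi_\tau,F\psi_\tau\ra=\sum_j\big\la F_{j-1}\cdots F_1\psi_\tau,\ sL^d\,i[\sH,F_j]\,F_{j+1}\cdots F_k\psi_\tau\big\ra .
\end{equation}
By \eqref{eq:apriori} and \eqref{eq:commbounds}, this is bounded uniformly in $L$ and $\tau$. The Arzel\`a--Ascoli theorem gives a subsequence along which these expectations converge for all products built from $R$ and a trigonometric basis of test functions. Convergence for all smooth test functions follows by approximation in norm.

The generators commute in the limit, so the limit is a state on a commutative algebra. In the GNS representation of this state, $0\le R\le1$ and $\|M(\ph)\|\le(n_*/\nu)\|\ph\|_{L^1}$. The joint spectrum is therefore contained in $\cX$, and $\mu_\tau$ is the spectral measure.
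\end{proof}

We fix this subsequence and a time $\tau$. For operators $O_L$ and a function $O\in L^1(\mu_\tau)$, we write $O_L\rightharpoonup O$ if
\[
\la F\psi_\tau,O_LF'\psi_\tau\ra\to\int\bar FF'\,O\,\rd\mu_\tau\qquad\text{for all polynomials }F,F' .
\]
The vectors $F\psi_\tau$ are bounded in the norm $\tn\cdot$, by \eqref{eq:apriori}.

Let $\eta$ run through the Fej\'er kernels on $\bT^d$. These are even, nonnegative trigonometric polynomials of integral one, and $\delta_\eta:=\int|\xi|\eta(\xi)\,\rd\xi\to0$. Put
\[
\bn^\eta(\xi)=\frac1{sL^d}\sum_y\eta(y/L-\xi)S_y .
\]
This is a finite sum of operators $M(\ph)$ with smooth coefficients in $\xi$. The corresponding function on $\cX$ is $\eta*n$. For large $L$ the weights $L^{-d}\eta(y/L-\xi)$ add up to one.

\begin{lemma}\label{lm:loceq}
Let $A$ be almost local, with symbol $a_L$, and let $f\in C(\bT^d)$. Then $|n|=1$ almost surely, and for all polynomials $F,F'$
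\[
\Big\la F\psi_\tau,\,L^{-d}\sum_xf(x/L)A_x\,F'\psi_\tau\Big\ra-\int\bar FF'\int f(\xi)\,a_L(n(\xi))\,\rd\xi\,\rd\mu_\tau\to0 .
\]
\end{lemma}

\begin{proof}
First let $A=s^{-k}S^{i_1}_{y_1}\cdots S^{i_k}_{y_k}$, with fixed distinct sites $y_j$. If $z_1,\dots,z_k$ are distinct too, then at most $k$ exchanges among the sites $y_j,z_j$ carry $A$ to the same product on the sites $z_j$. By Lemma \ref{lm:Q}(a), this replacement changes the first term by at most $C(1+\sum_j|z_j|)/L$.

We average over the $z_j$ with the weights $L^{-d}\eta(z_j/L)$. Coinciding sites have total weight $O(L^{-d})$. So $A_x$ may be replaced by $\prod_j\bn^\eta_{i_j}(x/L)$, at the cost of $C\delta_\eta+o(1)$. Let $L\to\infty$, and then $\delta_\eta\to0$. Since $\eta*n\to n$ in $L^2$ and $n$ is bounded,
\[
L^{-d}\sum_xf(x/L)A_x\rightharpoonup\int f\,n_{i_1}\cdots n_{i_k} .
\]

Now apply this to $s^{-4}G_{y_1y_2}G_{y_3y_4}$, with four distinct sites. This operator is null, so by Lemma \ref{lm:Q}(c) the limit is zero. Hence $\int\!\int(1-|n|^2)^2\,\rd\xi\,\rd\mu_\tau=0$, which means $|n|=1$.

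Next let $A$ be a fixed operator with finite support. Its symbol is a polynomial on $S^2$. Hence some linear combination $A'$ of the products above has the same symbol. Let $X$, with $|X|\ge2$, contain the supports of $A$ and $A'$. An operator on an irreducible representation of $SU(2)$ is determined by its expectations in coherent states, so $P_X(A-A')P_X=0$. By Lemma \ref{lm:Q}(a) and (b), $A-A'$ contributes $O(1/L)$.

Finally, for almost local $A$ and fixed $r$, the operators $\pi_rA$ stay in a bounded subset of a finite dimensional space. The claim holds for them by linearity, and we let $r\to\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:compact}]
For $w\ne0$ we have $G_{x,x+w}=Q_{x,x+w}G_{x,x+w}Q_{x,x+w}$. So Lemma \ref{lm:Q}(a) gives
\[
L^{-d}\sum_x|\la\psi_\tau,G_{x,x+w}\psi_\tau\ra|\le C|w|^2L^{-2}.
\]
Average this over $w$ with the weights $L^{-d}\eta(w/L-\xi_0)$. Let $L\to\infty$ and then $\delta_\eta\to0$. Using $|n|=1$, we find $\int\|n-n(\cdot+\xi_0)\|_{L^2}^2\,\rd\mu_\tau\le C|\xi_0|^2$. Fatou's lemma in Fourier space yields the $H^1$ bound.
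\end{proof}

\section{Convergence to Solutions of the Landau--Lifshitz Hierarchy}\label{sec:conv}

The following lemma closes the hierarchy.

\begin{lemma}\label{lm:close}
For fixed $w\ne0$ and $B\in C^\infty(\bT^d;\bR^3)$, we have $I_w(B)\rightharpoonup w_b\int B\cdot(n\times\partial_bn)$. Consequently, for every twist with gradient $(B_a)$,
\begin{equation}\label{eq:Jlim}
J(\Theta)\rightharpoonup\int B_a\cdot(n\times\partial_an).
\end{equation}
\end{lemma}

\begin{proof}
Write $x'=x+w$, and define
\[
A(x,y)=S_x\times S_{x'}-S_y\times(S_{x'}-S_x).
\]
Then $I_w(B)=I'+I''$, where
\begin{align*}
I'&=\frac{L^{1-d}}s\sum_xB(x/L)\cdot\big(\bn^\eta(x/L)\times(S_{x'}-S_x)\big),\\
I''&=\frac{L^{1-2d}}{s^2}\sum_{x,y}\eta\big((y-x)/L\big)\,B(x/L)\cdot A(x,y).
\end{align*}
Summation by parts in $x$ gives
\[
I'=-\frac{w_b}{sL^d}\sum_x\partial_b(B\times\bn^\eta)(x/L)\cdot S_x+O(1/L)
\]
in norm, for fixed $\eta$. Hence $I'\rightharpoonup w_b\int B\cdot((\eta*n)\times\partial_bn)$. As $\delta_\eta\to0$, this tends to the claimed limit in $L^1(\mu_\tau)$.

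It remains to bound $I''$. If $y\notin\{x,x'\}$, then
\[
A(x,y)=S_x\times S_{x'}+S_{x'}\times S_y+S_y\times S_x .
\]
This operator is null. Indeed, $(S_x\times S_{x'})\Omega=s\,\be\times(S_{x'}-S_x)\Omega$, and the three terms of this form cancel. Rotation covariance then gives the same for every $\Omega_n$. By Lemma \ref{lm:Q}(b),
\[
\|A(x,y)\chi\|\le C\big(\|Q_{xx'}\chi\|+\|Q_{xy}\chi\|+\|Q_{x'y}\chi\|\big).
\]
The operator $A(x,y)$ is also odd under $Z_{xx'}$. So \eqref{eq:odd} gives
\[
|\la\chi,A(x,y)\chi'\ra|\le\|Q_{xx'}\chi\|\,\|A(x,y)\chi'\|+\|A(x,y)\chi\|\,\|Q_{xx'}\chi'\| .
\]
Sum over $x$ at fixed $z=y-x$. By Lemma \ref{lm:Q}(a), the sum is at most
\[
CL^{d-2}|w|(|w|+|z|)\,\tn\chi\,\tn{\chi'} .
\]
These terms therefore contribute at most $(C\delta_\eta+o(1))\tn\chi\,\tn{\chi'}$ to $\la\chi,I''\chi'\ra$.

The remaining terms are $A(x,x)=iS_x$ and $A(x,x')=-iS_{x'}$. With their weights they add up to $i\eta(0)(S_x-S_{x'})+O(1/L)$. Since $S_x-S_{x'}$ is odd under $Z_{xx'}$, they contribute $O(L^{-d}\tn\chi\,\tn{\chi'})$. Letting $L\to\infty$ and then $\delta_\eta\to0$ proves the first claim.

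To obtain \eqref{eq:Jlim}, insert this limit into \eqref{eq:JI}. The tail of the sum over $y,z$ is uniformly small by Lemma \ref{lm:current}. By \eqref{eq:Dab}, the coefficient of $\int B_a\cdot(n\times\partial_bn)$ is $D_{ab}/D_L$, which tends to $\delta_{ab}$.
\end{proof}

\begin{theorem}\label{thm:hier}
The measures $\mu_\tau$ solve the hierarchy \eqref{eq:hier} in integrated form, also when any power of $\rho$ is inserted on both sides. For each $\tau$ we have $\rho>0$ almost surely. The variable $\se=\rho^{-1}-C_0$ satisfies
\begin{equation}\label{eq:energy}
\cE(n)\le\se\quad\mu_\tau\text{-almost surely},\qquad\int\se\,\rd\mu_\tau\le\liminf\la\psi_0,\sH\psi_0\ra .
\end{equation}
\end{theorem}

\begin{proof}
The unitary $e^{-i\sigma\theta\cdot S_\Lambda}$ turns $\Omega_n$ with velocity $\theta\times n$. Since $v$ has the symbol $\kappa n_3^2/2$, the symbol of $i[v,\theta\cdot S_\Lambda]$ is $-\kappa n_3\,\theta\cdot(n\times\be)$. So \eqref{eq:eom} and Lemmas \ref{lm:loceq} and \ref{lm:close} give
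\[
sL^d\,i[\sH,M(\ph)]\rightharpoonup\cV_\ph(n)
\]
at every time. Also $[\sH,R]=0$. We integrate \eqref{eq:deriv} in time and use dominated convergence to obtain the hierarchy.

For $\gamma>0$, polynomial approximation on $[0,1]$ shows that
\[
\int(\gamma+\rho)^{-1}\,\rd\mu_\tau=\lim\la\psi_\tau,(\gamma+R)^{-1}\psi_\tau\ra\le C_0+\liminf\la\psi_0,\sH\psi_0\ra .
\]
Letting $\gamma\to0$ gives $\rho>0$ and the second inequality in \eqref{eq:energy}.

For the first inequality, take the twist $\theta^x_y=L^{-1}y_aB_a(x/L)$. Since $h\ge0$ and $h$ is almost local,
\begin{equation}\label{eq:twist}
0\le e^{-i\Theta^x}h_xe^{i\Theta^x}=h_x-i[\Theta^x,h_x]-\tfrac12[\Theta^x,[\Theta^x,h_x]]+O(L^{-3}).
\end{equation}
Since $h$ is null, the symbol of $-\frac12[\Theta^x,[\Theta^x,h_x]]$ equals
\begin{equation}\label{eq:second}
\la\Theta^x\Omega_n,h_x\Theta^x\Omega_n\ra=\frac s2\sum_{y,z}h(y,z)(\theta^x_y\times n)\cdot(\theta^x_z\times n)=\frac{sD_{ab}}{2L^2}(B_a\times n)\cdot(B_b\times n).
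\end{equation}
The first equality is a computation in $\cM$ for $n=\be$, and it follows by rotation for other $n$.

We sum \eqref{eq:twist} over $x$, multiply by $L^{2-d}/(sD_L)$, and take the expectation in $\chi=RF\psi_\tau$ for a polynomial $F$. For the leading term,
\[
\la\chi,\sH_0\chi\ra=\la F\psi_\tau,(R-C_0R^2)F\psi_\tau\ra-\la\chi,\sV\chi\ra\longrightarrow\int|F|^2\rho^2\Big(\se-\frac\kappa2\int n_3^2\Big)\rd\mu_\tau .
\]
The first order term is given by \eqref{eq:Jlim}, and the second order term by Lemma \ref{lm:loceq} and \eqref{eq:second}. We obtain
\[
\int|F|^2\rho^2\Big[\se-\frac\kappa2\int n_3^2-\sum_a\int\Big(B_a\cdot(n\times\partial_an)-\frac12|B_a\times n|^2\Big)\Big]\rd\mu_\tau\ge0 .
\]
Polynomials are dense in $C(\cX)$, so the square bracket is nonnegative almost surely. This holds simultaneously for a countable set of $B$ that is dense in $L^2$. Letting $B_a$ approach $n\times\partial_an$ gives $\cE(n)\le\se$.
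\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
We use the superposition principle of Ambrosio and Trevisan (\cite{AT}, Theorem 7.1), which states the following. Let $\mu_\tau$ be a weakly continuous curve of probability measures on $\bR^{\mathbb N}$. Suppose that it solves the continuity equation for a Borel vector field $(V_j)$, tested against smooth functions of finitely many coordinates, and that $\int\!\int|V_j|\,\rd\mu_\tau\,\rd\tau<\infty$ for each $j$. Then $\mu_\tau$ is the family of time marginals of a probability measure on the integral curves of $(V_j)$.

Embed $\cX$ in $\bR^{\mathbb N}$ by the coordinates $\rho$ and $\la\ph_j,n\ra$, where $(\ph_j)$ is a real trigonometric basis. The vector field has the components $0$ and $\cV_{\ph_j}$; we set it to zero where $n\notin H^1$. It is integrable by Theorem \ref{thm:compact}. Theorem \ref{thm:hier} is the continuity equation for polynomial test functions. This suffices, because each coordinate is bounded on $\cX$.

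We thus get a measure $\bP$ on continuous curves in $\cX$, along which $\se$ is constant and \eqref{eq:weak} holds. By Fubini's theorem, almost every curve satisfies $|n(\tau)|=1$ and $\cE(n(\tau))\le\se$ for almost every $\tau$. Weak continuity and the compactness of $H^1\subset L^2$ extend both properties to every $\tau$. Finally, \eqref{eq:conv} follows from \eqref{eq:limit} and Proposition \ref{prop:nf}(iii).
\end{proof}

\section{Uniqueness and Stability}\label{sec:unique}

Let $K=1+2\max(-\kappa,0)$, and define
\[
\cA w=-\Delta w+\kappa w_3\be+Kw,\qquad q(w)=\tfrac12\la w,\cA w\ra\ge\tfrac12\big(\|w\|_{H^1}^2+|\kappa|\,\|w_3\|_{L^2}^2\big).
\]
On sphere-valued maps $q=\cE+K/2$, and \eqref{eq:LL} reads $\partial_\tau n=(\cA n)\times n$.

\begin{theorem}\label{thm:unique}
Let $n$ be a weak solution on $[-T,T]$ with $\cE(n(\tau))\le\se$ for all $\tau$. Let $m:[-T,T]\times\bT^d\to S^2$ be smooth, and put
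\[
g=\cA m,\qquad f=\partial_\tau m-g\times m,\qquad c_m=\|\nabla g\|_\infty+|\kappa|^{1/2}\|(g_1,g_2)\|_\infty .
\]
Then for $|\tau|\le T$, with $C$ depending only on $d$,
\[
q\big(n(\tau)-m(\tau)\big)\le\exp\big(C(1+c_m)T\big)\Big(\se-\cE(n(0))+q\big(n(0)-m(0)\big)+\int_{-T}^Tq(f)\Big).
\]
In particular, $n=m$ if $m$ solves \eqref{eq:LL}, $n(0)=m(0)$ and $\se=\cE(m(0))$.
\end{theorem}

\begin{proof}
Let $w=n-m$ and
\[
\cR=\se+\tfrac K2+q(m)-\la n,g\ra=\se-\cE(n)+q(w)\ge q(w).
\]
The first expression for $\cR$ is affine in $n$, so \eqref{eq:weak} allows us to differentiate it:
\[
\cR'=-\la\cA w,\partial_\tau m\ra-\la\cA n,n\times g\ra=-\la\cA w,f\ra-\la\cA w,w\times g\ra .
\]
The pairings are between $H^{-1}$ and $H^1$. In the second equality we used $\cA n=g+\cA w$ and $n=m+w$. Now
\[
\la\cA w,w\times g\ra=\int\partial_aw\cdot(w\times\partial_ag)+\kappa\int w_3(w_1g_2-w_2g_1),
\]
which is bounded in absolute value by $Cc_mq(w)$. Also $|\la\cA w,f\ra|\le q(w)+q(f)$. Gronwall's lemma completes the proof.
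\end{proof}

In one dimension the energy hypothesis can be dropped.

\begin{proposition}\label{prop:1d}
Let $d=1$ and $\kappa=0$. A weak solution $n$ that agrees with a smooth solution $m$ at $\tau=0$ agrees with it on $[-T,T]$.
\end{proposition}

\begin{proof}
Jerrard and Smets (\cite{JS}, Theorem 1) proved the following. If $m\in C_\tau H^3$ and $n\in L^\infty_\tau H^{1/2}$ are solutions on the circle, then there is a continuous function $\xi_*(\tau)\in\bT$ with
\[
\|n(\tau)-m(\tau,\cdot+\xi_*(\tau))\|_{L^2}\le C\|n(0)-m(0)\|_{L^2}.
\]
In our case $n(\tau)$ is therefore a translate of $m(\tau)$. If $m(0)$ is constant, we are done.

Otherwise energy conservation shows that, near each time, some Fourier coefficient $\hat m_k$ with $k\ne0$ does not vanish. We have $\hat n_k=e^{2\pi ik\xi_*}\hat m_k$. The equation gives $\partial_\tau\hat n_k=e^{2\pi ik\xi_*}\partial_\tau\hat m_k$. Hence $e^{2\pi ik\xi_*}$ is locally constant, and so $\xi_*$ is constant. Then $\cE(n(\tau))=\cE(m(0))$, and Theorem \ref{thm:unique} applies.
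\end{proof}

We next show that the initial data of Theorem \ref{thm:main} can be prepared by an external field.

\begin{proposition}\label{prop:prep}
Let $m_0:\bT^d\to S^2$ be smooth and $g_0=\cA m_0$. Let $\psi_L$ be any ground state of
\[
H_\kappa-\frac{D_L}{L^2}\sum_xg_0(x/L)\cdot S_x .
\]
Then $\la\psi_L,M(\ph)\psi_L\ra\to\la\ph,m_0\ra$ for all smooth $\ph$, and condition (a) holds.
\end{proposition}

\begin{proof}
The vector $\psi_L$ minimizes the expectation of $\sH-M(g_0)$. In the representation \eqref{eq:dressed} we use the trial state $\bigotimes_x|m_0(x/L)\ra$. For each $x$, this state equals $e^{-i\Theta^x}\Omega_{m_0(x/L)}$ up to a phase, for a twist with gradient $B_a=m_0\times\partial_am_0$. Expand in $\Theta^x$ as in \eqref{eq:twist}. The terms of order zero and one vanish because $h$ is null. By \eqref{eq:second}, the expectation of $h_x$ is
\[
\tfrac12sD_LL^{-2}|\nabla m_0(x/L)|^2+O(L^{-3}).
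\]
The expectation of $v_x$ is $\frac\kappa2m_{0,3}(x/L)^2+O(1/L)$. Hence the minimum is at most $\cE(m_0)-\la m_0,g_0\ra+o(1)$. In particular $\psi_L$ has low energy.

Pass to a subsequence along which the expectation of $\sH$ converges to some $\bar\se$ and Theorem \ref{thm:weak} applies. For sphere-valued $n$ we have
\[
\cE(n)-\la n,g_0\ra=\cE(m_0)-\la m_0,g_0\ra+q(n-m_0).
\]
The upper bound on the minimum therefore gives
\[
\Big(\bar\se-\int\cE(n(0))\,\rd\bP\Big)+\int q(n(0)-m_0)\,\rd\bP\le0 .
\]
Both terms are nonnegative. So $n(0)=m_0$ almost surely, and $\bar\se=\cE(m_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nls}]
Define $m$ by $m_1+im_2=\eps e^{i\kappa\tau}u$ and $m_3=(1-\eps^2|u|^2)^{1/2}$. The residual $f$ of Theorem \ref{thm:unique} satisfies
\[
f_1+if_2=i\eps e^{i\kappa\tau}\Big[(1-m_3)\Delta u+u\Delta m_3+\big(\kappa(1-m_3)-b_0|u|^2\big)u\Big].
\]
Since $\kappa=2b_0/\eps^2$, this is $O(\eps^3)$ in $C^1(\bT^d)$. From $f\cdot m=0$ we get $f_3=O(\eps^4)$ in the same norm. Thus $q(f)=O(\eps^6)$. Also $\nabla g=O(1)$ and $(g_1,g_2)=O(\eps)$, so $c_m$ is bounded uniformly in $\eps$.

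Let $\bP$ be any limit from Theorem \ref{thm:weak}. As in Step 5 of Section \ref{sec:outline}, $n(0)=m_0$ and $\se=\cE(m_0)$ almost surely. Theorem \ref{thm:unique} gives $\|n(\tau)-m(\tau)\|_{H^1}\le C\eps^3$ almost surely. Since $a^*_{x\uparrow}a_{x\downarrow}=S_x^1+iS^2_x$, the claim follows from \eqref{eq:conv} with $k\le2$.
\end{proof}

\appendix

\section{Some Technical Bounds}

\begin{proof}[Proof of Lemma \ref{lm:Q}]
(a) The exchange $Z_{xy}$ is the identity on the range of $P_{\{x,y\}}$, which gives the first bound. Let $x=x_0,x_1,\dots,x_l=y$ be a self-avoiding nearest neighbour path. Then $Q_{xy}=U^*Q_{x_0x_1}U$, where $U=Z_{x_1x_2}\cdots Z_{x_{l-1}x_l}$. For unitaries we have $\|(1-U_1U_2)\chi\|\le\|(1-U_1)\chi\|+\|(1-U_2)\chi\|$. Hence
\begin{equation}\label{eq:path}
\|Q_{xy}\chi\|\le2\sum_{j=1}^l\|Q_{x_{j-1}x_j}\chi\| .
\end{equation}
Take the translates of one path of length at most $d|w|$, square, and sum over $x$. This gives the second bound.

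(b) All the operators involved commute with the projections $\Pi_x$, and $Q_{xy}\ge1-\Pi_x$. So it is enough to work on the range of $\Pi_X$. There, with $S_X=\sum_{x\in X}S_x$,
\[
\sum_{x\ne y\in X}G_{xy}=s|X|(s|X|+1)-S_X^2\ge1-P_X,
\]
and $G_{xy}\le CQ_{xy}$.

(c) Write $P_r=P_{\Lambda_r}$. By Schur's lemma,
\[
P_r=(2s|\Lambda_r|+1)\int|n\ra\la n|^{\otimes\Lambda_r}\,\rd n,
\]
with the normalized measure on $S^2$. Since $A$ is null, $\|(\pi_rA)\Omega_n\|\le\|A-\pi_rA\|$. Therefore
\[
\|(\pi_rA)P_r\|\le C(1+r)^d\|A-\pi_rA\|,
\]
and the same holds for $A^*$. So $A^{(r)}=(1-P_r)(\pi_rA)(1-P_r)$ approximates $A$ faster than every power of $r$, and it equals $A$ once $\Lambda_r=\Lambda$.

Put $A^{(-1)}=0$. Since $P_r\le P_{r-1}$, the difference $A^{(r)}-A^{(r-1)}$ is unchanged when multiplied by $1-P_r$ on either side. Let $\eps_r$ be the supremum of its norm over the family; this sequence decays faster than every power. Then
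\[
|\la\chi,A\chi'\ra|\le\sum_r\eps_r\|(1-P_r)\chi\|\,\|(1-P_r)\chi'\| .
\]
By (b) and \eqref{eq:path}, $1-P_r\le C(1+r)^p\sum_{\ell\subset\Lambda_{r+1}}Q_\ell$ for some $p=p(d)$. The claim follows from the Schwarz inequality, with $c_\ell=C\sum_{r:\,\ell\subset\Lambda_{r+1}}(1+r)^p\eps_r$.
\end{proof}

\end{document}
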